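\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bv}{\mathbf v}
\newcommand{\op}{\mathrm{op}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Dk}{\jp{D}^{\kappa}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarkk}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

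\begin{document}

\title[Modified Scattering near the Dirac Sea]{Global Existence and Modified Scattering near the Dirac Sea for a Class of Reduced Bogoliubov--Dirac--Fock Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirac sea is asymptotically stable for the time-dependent reduced Bogoliubov--Dirac--Fock equation in three dimensions, with the Coulomb interaction and a class of smooth ultraviolet cut-offs. The perturbation may be non-neutral. It may be small with an arbitrary coupling constant, or arbitrary with a small coupling constant. The potential decays at the sharp rate $t^{-1}$ and becomes self-similar, and the state scatters after a logarithmic phase correction. The limiting potential and the phase are governed by the renormalized coupling constant, which Gravejat, Lewin, and S\'er\'e [Comm. Math. Phys. 286 (2009), 179--215] obtained for ground states. The proof combines a low-frequency normal form, a decay estimate for electron--positron pairs in a long-range field, and a comparison with the flow in which the potential is switched off.
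\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and Reformulation}
The reduced Bogoliubov--Dirac--Fock (BDF) equation
\begin{equation}\label{eq:main}
i\partial_tP=[H+V,P],\qquad V=\alpha|x|^{-1}*\rho[P-P_-],\qquad P(0)=P_-+Q_0,
\end{equation}
is a mean-field model for electrons, positrons, and the polarizable vacuum. The unknown $P(t)$ is a self-adjoint operator on $L^2(\R^3;\mathbb C^4)$, and $\alpha>0$ is the bare coupling constant. With $D=-i\nabla$ and the Dirac matrices $\boldsymbol\alpha,\beta$,
\[
H=E(D)S(D),\qquad S(p)=\frac{\boldsymbol\alpha\cdot p+\beta}{\jp p},\qquad P_\pm=\frac{1\pm S(D)}2 .
\]
The stationary solution $P=P_-$ is the Dirac sea.

The model needs an ultraviolet cut-off. We use the smooth cut-offs of \cite{GLS}, for which $E(p)=\jp p(1+\zeta(|p|^2/\Lambda^2))$. We assume that $E\ge1$ is smooth and radial, and that
\begin{equation}\label{eq:E}
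\nabla^2E\ge c>0,\qquad |\partial^\gamma E(p)|\le C_\gamma\jp p^{2-|\gamma|}\quad\text{for all }\gamma .
\end{equation}
For example, $\zeta(x)=\sqrt{1+x}-1$ is admissible in \cite{GLS} and satisfies \eqref{eq:E} for every $\Lambda>0$. Indeed, in this case $E^2=1+ar^2+br^4$ with $r=|p|$ and $a,b>0$, so
\[
E'/r=(a+2br^2)/E,\qquad E''=(a+6br^2+3abr^4+2b^2r^6)/E^3 .
\]

The density $\rho[Q]$ is formally $\tr_{\mathbb C^4}Q(x,x)$. To define it, fix a real radial $\chi\in C_c^\infty(\{|p|<2\})$ equal to $1$ for $|p|\le1$. Put $\chi_n=\chi(D/n)$ and, for Schwartz functions $\varphi$,
\begin{equation}\label{eq:density}
\jp{B,Y}=\lim_{n\to\infty}\Tr(B\chi_nY\chi_n),\qquad \int\varphi\,\rho[Q]\,dx=\jp{\varphi,Q}.
\end{equation}
This is the usual density when $Q$ is trace class. Let
\[
\cC=L^2\cap\dot H^{-1},\qquad \cV=\{V\in L^6:\nabla V\in H^1\},\qquad \norm V_\cV=\norm{\nabla V}_{H^1}.
\]
Convolution with $|x|^{-1}$ is an isomorphism from $\cC$ to $\cV$. Given $V\in L^1_{\rm loc}([0,\infty);\cV)$, let $U(t,s)$ be the propagator of $H+V$, let $U(t)=U(t,0)$, and set
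\[
R(t)=U(t)P_-U(t)^{-1}-P_-,\qquad Q(t)=R(t)+U(t)Q_0U(t)^{-1}.
\]
A \emph{solution} of \eqref{eq:main} is a real $V\in L^\infty_{\rm loc}([0,\infty);\cV)$ such that $V=\alpha|x|^{-1}*\rho[Q]$; then $P=P_-+Q$. Lemma~\ref{lem:lip} shows that, for every $V$ in this space, $Q(t)$ is Hilbert--Schmidt and $\rho[Q(t)]$ exists in $\cC$.

\subsection{Main Results}
Write $\norm\cdot_{\tr}$ for the trace norm, and let
\[
\norm{Q_0}_*=\norm{\jp D^2\jp xQ_0\jp x\jp D^2}_{\tr}.
\]

\begin{mainthm}\label{thm:1}
Assume \eqref{eq:E} and let $\alpha_0>0$. There is $\bar\eps>0$, depending only on $E$ and $\alpha_0$, with the following property. If $0<\alpha\le\alpha_0$, $Q_0=Q_0^*$, and
\[
\alpha\norm{Q_0}_*=\eps_0\le\bar\eps,
\]
then \eqref{eq:main} has a unique global solution, and for all $t\ge0$
\begin{equation}\label{eq:decay}
\jp t\norm{V(t)}_\infty+\jp t^{1/2}\norm{\nabla V(t)}_2+\jp t^{5/4}\norm{\Delta V(t)}_2\ls\eps_0 .
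\end{equation}
\end{mainthm}

For an operator $Y$, let $Y_{\rm d}=P_+YP_++P_-YP_-$ and $Y_{\rm o}=Y-Y_{\rm d}$ be its diagonal and off-diagonal parts. The velocity operator is $\bv=S(D)\nabla E(D)$, so that $F(\bv)=\sum_\pm F(\pm\nabla E(D))P_\pm$. Define
\begin{equation}\label{eq:B}
B_\Lambda=\frac1\pi\int_0^\infty\frac{r^2(1+2r^2/3)}{(1+r^2)^2E(r)}\,dr,\qquad
\alpha_{\rm ph}=\frac{\alpha}{1+\alpha B_\Lambda}.
\end{equation}

\begin{mainthm}\label{thm:2}
Consider the solution of Theorem~\ref{thm:1}, and let $\theta(t,v)=\int_0^tV(s,sv)\,ds$. The limit
\[
Q_\infty=\lim_{t\to\infty}e^{i\theta(t,\bv)}e^{itH}Q(t)e^{-itH}e^{-i\theta(t,\bv)}
\]
exists in the Hilbert--Schmidt norm, and the diagonal parts converge in the trace norm. The signed measure $\mu$ defined by $\int F\,d\mu=\Tr(F(\bv)(Q_\infty)_{\rm d})$ has total mass $\Tr Q_0$. Moreover, as $t\to\infty$,
\begin{equation}\label{eq:selfsim}
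tV(t,tv)\longrightarrow V_\infty(v):=\alpha_{\rm ph}\,(|\cdot|^{-1}*\mu)(v)\qquad\text{in }L^\infty\cap\dot H^1,
\end{equation}
and $\theta(t,v)=(V_\infty(v)+o(1))\log t$ uniformly in $v$.
\end{mainthm}

\begin{remarkk}
\begin{enumerate}
\item Neither $\alpha$ nor $\alpha B_\Lambda$ has to be small. If $\alpha$ is small, then $Q_0$ may be large. For instance, it may be the projection onto $N$ Schwartz functions in the range of $P_+$, which describes $N$ real electrons added to the sea.
\item If $\Tr Q_0\ne0$, then $V_\infty\neq0$, and the first two rates in \eqref{eq:decay} are sharp. The outgoing particles carry the bare charge $\Tr Q_0$, but their field is reduced by the factor $1+\alpha B_\Lambda$. The substitution $z=r/\jp r$ identifies $B_\Lambda$ with the constant $B^\zeta_\Lambda(0)=\frac2{3\pi}\log\Lambda+O(1)$ of \cite[Theorem~1]{GLS}.
\item We do not treat the exchange term, the sharp cut-off, or cut-offs for which $E$ grows faster than $|p|^2$. The solutions are constructed in the class defined above, which does not require finite kinetic energy. Conservation of energy is neither used nor claimed.
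\end{enumerate}
\end{remarkk}

\subsection{Previous Results}
The BDF model was proposed by Chaix and Iracane \cite{CI}, and its polarized vacuum was constructed by Hainzl, Lewin, and S\'er\'e \cite{HLSe}. Gravejat, Lewin, and S\'er\'e \cite{GLS} introduced the smooth cut-offs. They proved the charge renormalization formula in \eqref{eq:B} for ground states of the reduced model. For the evolution problem, Hainzl, Lewin, and Sparber \cite{HLSp} proved global existence with the sharp cut-off, exchange term included. Canc\`es and Stoltz \cite{CS} developed the corresponding Cauchy theory for crystals. These works do not describe the nonlinear behavior at large times.

Scattering near a translation-invariant state of the Hartree equation was first proved by Lewin and Sabin \cite{LS}, for short-range interactions. See \cite{CHP,BHS,NY3} for later results, and \cite{DSM} for a massless reduced Dirac--Fock equation. For the Coulomb interaction, Nguyen and You \cite{NY1} analyzed the linearized problem near a homogeneous gas. When there is no background state, modified scattering goes back to Dollard \cite{Do} in the linear case and to Hayashi and Naumkin \cite{HN} for small solutions of the Hartree equation. It was extended to density matrices of infinite rank in \cite{NY2,KLYY}.

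To our knowledge, Theorems~\ref{thm:1} and~\ref{thm:2} give the first decay rate and the first scattering result for the Coulomb dynamics of the massive Dirac sea.

\subsection{New Ingredients}
As in \cite{LS}, we solve for the potential and invert the linear response of the sea. Three further ideas are needed because $\norm{V(t)}_\infty$ is not integrable.

First, pairs are created by the source $[V,P_-]$, whose size is $\norm{\nabla V}_2\sim t^{-1/2}$. This slow decay comes from low frequencies, where $V$ varies slowly in time. A pair has energy at least $2$, so this interaction is non-resonant, and a normal form in the sense of Shatah \cite{Sh} removes it. Cui and Shi \cite{CuiShi} use the absence of time resonances at low frequency in a similar way to admit non-neutral data for the Euler--Poisson--Korteweg system.

Second, we expand the propagators of the two bands separately. In every term of the expansion for a pair, the phases of the electron and of the positron add up to a uniformly convex function. This gives the integrable decay $(t-s)^{-3/2}$, with a loss $(t/s)^{C\eps}$.

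Third, this loss must not appear in the bound $V=O(1/t)$. We show that the density at time $t$ and at frequencies $|k|\le L/t$ hardly changes if the potential is switched off after time $L^{10}$. The loss then becomes $L^{C\eps}$, which the Coulomb kernel absorbs. In particular, no spatial weights have to be propagated.

\subsection{Sketch of the Proof}
Fix $\kappa=2/5$. Extend potentials by zero to $t<0$, and define
\begin{multline*}
\norm V_X=\sup_{t\ge0}\Big[\jp t^{1/2}\norm{\nabla V(t)}_2+\jp t\norm{\wh V(t)}_1\\
+\jp t^{5/4}\Big(\norm{|k|^\kappa\wh V(t)}_1+\norm{\Delta V(t)}_2+\sup_{0\le h\le1}\norm{\nabla V(t)-\nabla V(t-h)}_2\Big)\Big].
\end{multline*}
Since $\kappa<1/2$, we have $\norm{\jp k^\kappa\wh V}_1\ls\norm V_\cV$, and hence
\begin{equation}\label{eq:Xemb}
\norm V_X\ls\sup_t\,\jp t^{5/4}\norm{V(t)}_\cV .
\end{equation}
The part of $R$ that is linear in $V$ is
\[
R^\lin(t)=-i\int_0^te^{-i(t-s)H}[V(s),P_-]e^{i(t-s)H}\,ds .
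\]
With $\cK V=-|x|^{-1}*\rho[R^\lin]$, equation \eqref{eq:main} becomes
\[
V=\cT(V):=\alpha(1+\alpha\cK)^{-1}\big(|x|^{-1}*\rho[Q-R^\lin]\big).
\]
The main estimate is that, for real $V$ and small $\eps>0$,
\begin{equation}\label{eq:goal}
\norm V_X\le\eps\quad\Longrightarrow\quad\norm{\cT(V)}_X\le C_1\alpha(\eps^2+\norm{Q_0}_*).
\end{equation}
A Lipschitz estimate on finite time intervals then gives the fixed point.

\subsection{Organization}
Section~2 develops the linear theory. Section~3 performs the normal form and proves the Hilbert--Schmidt bounds. Section~4 proves \eqref{eq:goal}, and Section~5 deduces the two theorems.

\section{Preliminaries}

\subsection{Notation}
We write $f(x)=\int\wh f(k)e^{ik\cdot x}dk$, $S=S(D)$, and
\[
\omega(k,p)=E(p+k)+E(p),\qquad g(\tau)=\min\{\tau^{-9/10},\tau^{-3/2}\}.
\]
Implicit constants depend only on $E$ and $\alpha_0$ unless stated otherwise. We often use
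\begin{equation}\label{eq:conv}
\int_0^tg(t-s)\jp s^{-a}ds\ls\jp t^{-a},\qquad 0\le a\le 3/2 .
\end{equation}

For an operator $Y$ with kernel $Y(x,y)$, let $\norm Y_r=\norm{Y(x,y)}_{L^r_xL^2_y}$. Thus $\norm Y_2$ is the Hilbert--Schmidt norm. Left multiplication acts on $Y$ as on a Hilbert-valued function of $x$. In particular, Sobolev's inequality applies, and $P_\pm$ are bounded for $1<r<\infty$. If $1/r=1/r_1+1/r_2$, then
\begin{equation}\label{eq:mixed}
\norm{YB}_r\le\norm Y_r\norm B_\op,\quad \norm Y_4^2\ls\norm Y_2\norm Y_{L^2\to L^\infty},\quad
\norm{\rho[Y_1Y_2^*]}_r\le\norm{Y_1}_{r_1}\norm{Y_2}_{r_2}.
\end{equation}
Since $P_-+R$ is idempotent, we have the familiar identity (see \cite{HLSe})
\begin{equation}\label{eq:square}
R_{\rm d}=SR^2 .
\end{equation}

\subsection{Oscillatory Integrals}
Given points $p_1,\dots,p_J$, let $d(p)=\min_j\jp{p-p_j}$. We call $a$ a \emph{symbol of order $-\nu$ and size $N$} with these centers if
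\[
|\partial^\gamma a|\le Nd^{-\nu-|\gamma|}\qquad\text{for }|\gamma|\le4 .
\]
The cut-offs $\chi((p-p_j)/n)$ are symbols of order $0$, uniformly in $n\ge1$.

\begin{lemma}\label{lem:osc}
Let $a$ have order $-\nu$ and size $1$, with $0\le\nu<3$. Let $\psi(p)=x\cdot p+\sum_j\tau_jE(p-p_j)$, with $\tau_j\ge0$ and $\tau=\sum\tau_j>0$. Then
\[
\Big|\int a\,e^{\pm i\psi}dp\Big|\ls J^6\min\{\tau^{-3/2},\tau^{-(3-\nu)/2}\}.
\]
The integral exists as the limit obtained by inserting the above cut-offs, and the bound is uniform in $n$.
\end{lemma}

\begin{proof}
By \eqref{eq:E}, $\psi$ has a unique critical point $p_0$, and $|\nabla\psi|\ge c\tau|p-p_0|$. Also $|\partial^\gamma\psi|\ls\tau d^{2-|\gamma|}$ for $|\gamma|\ge2$. Put $r=\tau^{-1/2}$ and $\eta=\prod_{j=0}^J(1-\chi((p-p_j)/r))$. Then
\[
\int|(1-\eta)a|\,dp\ls J^2\min\{r^3,r^{3-\nu}\}.
\]
On the support of $\eta$ we have $d\ge\max\{1,r\}$ and $|p-p_0|\ge r$. Hence, for $|\gamma|\le4$,
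\[
|\partial^\gamma(\eta a)|\ls J^4\max\{1,r\}^{-\nu}r^{-|\gamma|},\qquad
\Big|\partial^\gamma\frac{\nabla\psi}{|\nabla\psi|^2}\Big|\ls\frac{r^{2-|\gamma|}}{|p-p_0|}.
\]
After four integrations by parts, the integrand is at most $CJ^4\max\{1,r\}^{-\nu}r^4|p-p_0|^{-4}$. This gives the bound. The limit in $n$ exists by dominated convergence.
\end{proof}

\subsection{Symbol Bounds}
We write operators as $M=\int e^{ik\cdot x}M(k,D)\,dk$. Let $d_k(p)$ and $e_k(p)$ be the minimum and the maximum of $\jp p$ and $\jp{p+k}$. Note that $e_k\gtrsim\jp k$. Define
\[
m_M(k)=\sup_{p,\ |\gamma|\le4}e_k\,d_k^{|\gamma|}\,|\partial_p^\gamma M(k,p)|,\qquad \norm M_{\cM^s}=\norm{\jp k^sm_M}_2 .
\]
Multiplication by $P_\pm$ on either side is bounded on $\cM^s$. If $\wh f$ is supported in $|k|\le2$, let $A_f$ be the off-diagonal operator with symbol $-f_{\rm o}(k,p)/\omega(k,p)$. It satisfies
\begin{equation}\label{eq:homological}
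[H,A_f]=-Sf_{\rm o}=-[f,P_-].
\end{equation}

\begin{lemma}\label{lem:symbol}
Let $\varphi$ be a function of $x$, and let $f$ be as above.
\begin{enumerate}[label=(\roman*)]
\item $\norm{\varphi_{\rm o}}_{\cM^s}\ls\norm{\jp k^s|k|\wh\varphi}_2$ and $\norm{\Dk\varphi_{\rm o}}_\op\ls\norm{|k|^\kappa\wh\varphi}_1$.
\item $M$ and $\Dk M$ map $L^2\to L^1$ and $L^4\to L^{4/3}$ with norm $\ls\norm M_{\cM^0}$, also on Hilbert-valued functions.
\item $\norm{A_f}_{\cM^1}+\norm{\jp D^{\kappa+3/4}A_f}_2\ls\norm{\nabla f}_2$, and $\norm{A_f}_r\ls\norm{\nabla f}_{\dot H^{3/2-3/r}}$ for $2\le r\le4$.
\item $\norm{\varphi_{\rm d}A_f}_{\cM^1}+\norm{A_f\varphi_{\rm d}}_{\cM^1}\ls(\norm{\wh\varphi}_1+\norm{\Delta\varphi}_2)\norm{\nabla f}_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The symbol of $P_\pm\varphi P_\mp$ is $\wh\varphi(k)(P_\pm(p+k)-P_\pm(p))P_\mp(p)$. Distinguishing the cases $|k|\le e_k/2$ and $|k|>e_k/2$, we find $m_{\varphi_{\rm o}}\ls|k||\wh\varphi|$. The second bound follows from $|k|e_k^{\kappa-1}\ls|k|^\kappa$.

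(ii) The function $\jp{p+k}^\kappa M(k,p)$ is a symbol of order $-3/5$ and size $Cm_M(k)$, with centers $0$ and $-k$. Its Fourier transform in $p$ is bounded by $Cm_M(k)h(z)$, where
\[
h(z)=\min\{|z|^{-12/5},|z|^{-4}\}\in L^1 .
\]
To see this, integrate by parts four times, after removing balls of radius $1/|z|$ around the centers if $|z|\le1$. By Plancherel's theorem, $\Dk Mu(x)=\int b_z(x)u(x-z)\,dz$ with $\norm{b_z}_2\ls h(z)\norm M_{\cM^0}$. H\"older's inequality gives the claim for $\Dk M$. The claim for $M$ follows because $\jp D^{-\kappa}$ has an integrable kernel.

(iii) We have $|\partial_p^\gamma A_f(k,p)|\ls|k\wh f(k)|\jp p^{-3-|\gamma|}$ and $\kappa+3/4<3/2$. This gives the first bound. For the second, apply Sobolev's inequality to $x\mapsto A_f(x,x-z)$, and then Minkowski's inequality in $L^2_z$.

(iv) The symbol of $\varphi_{\rm d}A_f$ is $\int_{|k'|\le2}\varphi_{\rm d}(k-k',p+k')A_f(k',p)\,dk'$. Since $\jp p^{-1}\ls\jp k/e_k$, we get $m_{\varphi_{\rm d}A_f}\ls\jp k(|\wh\varphi|*|k\wh f|)$. The same bound holds for $A_f\varphi_{\rm d}$. Apply Young's inequality, with $\wh\varphi$ in $L^1$ at frequencies below $1$ and in $L^2$ at frequencies above $1$.
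\end{proof}

By (ii), a bounded operator $B$ and Hilbert--Schmidt operators $Y_1,Y_2$ satisfy the first of the following bounds. The second follows from the first, from (i), and from \eqref{eq:mixed}:
\begin{equation}\label{eq:product}
|\Tr(BY_1Y_2^*)|\ls\norm B_{\cM^0}\norm{Y_1}_4\norm{Y_2}_4,\qquad
\norm{\rho[(Y_1Y_2^*)_{\rm o}]}_\cC\ls\norm{Y_1}_4\norm{Y_2}_4 .
\end{equation}

\subsection{Linear Estimates}
In this subsection $V\in L^1_{\rm loc}([0,\infty);\cV)$ may be complex. Let $W(t,s)$ be the propagator of $H+V_{\rm d}$; it commutes with $P_\pm$. For a large constant $C_0$, put
\[
\Gamma(t,s)=\exp\Big(C_0\int_s^t\norm{\jp k^\kappa\wh V(t')}_1dt'\Big).
\]

\begin{lemma}\label{lem:dyson}
Let $\tau=t-s>0$, $\Gamma=\Gamma(t,s)$, $W=W(t,s)$, and $W_0=e^{-i\tau H}$.
\begin{enumerate}[label=(\roman*)]
\item The operator $W_\kappa=\Dk W\jp D^{-\kappa}$ satisfies
\begin{gather*}
\norm{W_\kappa}_\op\ls\Gamma,\qquad\norm{W_\kappa}_{L^1\to L^\infty}\ls\Gamma\tau^{-3/2},\\
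\norm{W_\kappa Y}_4\ls\Gamma\min\{\tau^{-3/4}\norm Y_{4/3},\ \norm{\jp D^{3/4}Y}_2\}.
\end{gather*}
\item If $B$ and $M$ are bounded and off-diagonal, then
\begin{align*}
|\jp{B,WMW^{-1}}|&\ls\Gamma\, g(\tau)\norm B_{\cM^{-1}}\norm M_{\cM^1},\\
|\jp{B,WMW^{-1}-W_0MW_0^{-1}}|&\ls(\Gamma-1)\,g(\tau)\norm B_{\cM^{-1}}\norm M_{\cM^1}.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $W$ in its Dyson series and each $V$ in plane waves:
\[
WP_\pm=\sum_{n\ge0}(-i)^n\int_{s<t_1<\dots<t_n<t}\int\prod_{j=1}^n\wh V(t_j,\ell_j)\;e^{iq_n\cdot x}a(D)e^{\mp i\psi(D)}\,d\ell\,dt_1\cdots dt_n .
\]
Here $q_j=\ell_1+\dots+\ell_j$, $q_0=0$, $t_0=s$, $t_{n+1}=t$, and
\[
a(p)=P_\pm(p+q_n)\cdots P_\pm(p+q_0),\qquad\psi(p)=\sum_{j=0}^n(t_{j+1}-t_j)E(p+q_j).
\]
The function $\jp{p+q_n}^\kappa a(p)\jp p^{-\kappa}$ is a symbol of order $0$ and size $C^{n+1}\prod\jp{\ell_j}^\kappa$, with $n+1$ centers. For each term, the bounds in (i) follow from Plancherel's theorem, Lemma~\ref{lem:osc}, interpolation, and $H^{3/4}\subset L^4$. The factor $e^{iq_n\cdot x}$ does not change Lebesgue norms. Summing the series gives $\Gamma$.

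For (ii), assume that $M=P_+MP_-$; the other block is treated in the same way. The inverse $W^{-1}$ is the adjoint of the propagator associated with $\overline V$. So the terms of $P_-W^{-1}$ have the form $e^{-i\psi'(D)}a'(D)^*e^{-iq'\cdot x}$. A pair of terms, of orders $n$ and $n'$, contributes
\[
\iint\tr\big[B(k',p+k+q)\,a(p+k)M(k,p)a'(p)^*\big]\,e^{-i\psi(p+k)-i\psi'(p)}\,dp\,dk,
\]
where $q=q_n$ and $k'=q'-q-k$. The phase is as in Lemma~\ref{lem:osc}, with total time $2\tau$. If $d$ refers to all the centers that occur, then
\[
e_k(p)^{-1}e_{k'}(p+k+q)^{-1}\ls d^{-6/5}\jp{k'}^{-4/5}\ls d^{-6/5}\jp{k'}^{-1}\jp k\jp q^\kappa\jp{q'}^\kappa .
\]
Apply Lemma~\ref{lem:osc} with $\nu=6/5$, and then the Cauchy--Schwarz inequality in $k$. The contribution is at most
\[
C^{n+n'+1}\jp q^\kappa\jp{q'}^\kappa g(\tau)\norm B_{\cM^{-1}}\norm M_{\cM^1}.
\]
Summing over all $n,n'$ gives the first bound. Summing over $n+n'\ge1$ gives the second.
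\end{proof}

Elements of $\cM^1$ need not be Hilbert--Schmidt. They become so after integration in time, because different times are almost orthogonal.

\begin{lemma}\label{lem:source}
Let $I=[t_1,t_2]$ with $|I|\le1$, let $M\in L^{100}(I;\cM^1)$ be off-diagonal, and let
\[
Y_I=\int_IW(t_2,s)M(s)W(s,t_2)\,ds .
\]
For $T\ge t_2$, with constants depending on an upper bound for $\Gamma(t_2,t_1)$,
\begin{align*}
\norm{\Dk Y_I}_2&\ls|I|^{1/20}\norm M_{L^2(I;\cM^0)},\\
\norm{\Dk W(T,t_2)Y_I}_4&\ls\Gamma(T,t_1)\jp{T-t_2}^{-3/4}\norm M_{L^{100}(I;\cM^0)}.
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $M=P_\pm MP_\mp$. Let $Y^0(t)=\int_{t_1}^te^{-i(t-s)H}M(s)e^{i(t-s)H}ds$ for $t\in I$. Up to a constant, $\norm{\Dk Y^0(t)}_2^2$ equals
\[
\iint ds\,ds'\iint\jp{p+k}^{2\kappa}\tr\big[M(s;k,p)M(s';k,p)^*\big]e^{\pm i(s-s')\omega(k,p)}dp\,dk .
\]
The amplitude has order $2\kappa-2=-6/5$. By Lemma~\ref{lem:osc}, this expression is
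\[
\ls\iint g(|s-s'|)\norm{M(s)}_{\cM^0}\norm{M(s')}_{\cM^0}\,ds\,ds'\ls|I|^{1/10}\norm M^2_{L^2(I;\cM^0)} .
\]
The first claim follows from $\norm{\Dk V\jp D^{-\kappa}}_\op\ls\norm{\jp k^\kappa\wh V}_1$ and
\[
Y_I=Y^0(t_2)-i\int_IW(t_2,s)[V_{\rm d},Y^0](s)W(s,t_2)\,ds .
\]

Next, Lemmas~\ref{lem:symbol}(ii) and~\ref{lem:dyson}(i) give
\[
\norm{\Dk W(T,t_2)Y_I}_{L^2\to L^\infty}\ls\Gamma(T,t_1)(T-t_2)^{-3/2}\norm M_{L^1(I;\cM^0)} .
\]
By \eqref{eq:mixed} and H\"older's inequality in time,
\[
\norm{\Dk W(T,t_2)Y_I}_4\ls\Gamma(T,t_1)|I|^{153/200}(T-t_2)^{-3/4}\norm M_{L^{100}(I;\cM^0)} .
\]
This is enough if $T-t_2\ge1$. Otherwise, apply it to the pieces $I\cap\{2^{-j}\le T-s\le2^{1-j}\}$, $j\ge0$, and sum, using $153/200>3/4$.
\end{proof}

\subsection{The Linear Response}
Let $\mathbf n(p)=(p,1)/\jp p\in\mathbb S^3$. Then $\tr P_\pm(p+k)P_\mp(p)=\frac12|\mathbf n(p+k)-\mathbf n(p)|^2$. Since $\wh{\rho[Y]}(k)=(2\pi)^{-3}\int\tr Y(k,p)\,dp$, we obtain
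\[
\wh{\cK V}(t,k)=\int_0^tK(t-s,k)\wh V(s,k)\,ds,\qquad
K(\tau,k)=\int\frac{|\mathbf n(p+k)-\mathbf n(p)|^2}{2\pi^2|k|^2}\sin(\tau\omega)\,dp .
\]

\begin{lemma}\label{lem:response}
For $0\le\alpha\le\alpha_0$, the operator $(1+\alpha\cK)^{-1}$ acts on $\wh V(\cdot,k)$ as $1+G(\cdot,k)*$, where $|G(\tau,k)|\ls g(\tau)$. As $k\to0$, the function $G(\cdot,k)$ has a limit $G(\cdot,0)$ in $L^1(0,\infty)$, and
\[
1+\int_0^\infty G(\tau,0)\,d\tau=(1+\alpha B_\Lambda)^{-1}.
\]
In particular, by \eqref{eq:conv}, $(1+\alpha\cK)^{-1}$ is bounded on $X$.
\end{lemma}

\begin{proof}
The amplitude of $K$ is $O(e_k^{-2})$, and it is a symbol of order $-6/5$ and size $C\jp k^{-4/5}$. Hence $|K|\ls\jp k^{-4/5}g(\tau)$. The kernel $K$ depends on $k$ only through $\lambda=|k|$. Take $k=(\lambda,0,0)$. The amplitude is then $(2\pi^2)^{-1}|\int_0^1\partial_1\mathbf n(p+uk)\,du|^2$, which is positive and smooth up to $\lambda=0$. By dominated convergence, $\lambda\mapsto K\in L^1(0,\infty)$ is continuous on $[0,\infty]$, with value $0$ at infinity.

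Let $\nu_k$ be the image of the amplitude times $dp$ under $p\mapsto\omega(k,p)$. As $\omega(k,\cdot)$ is uniformly convex, $\nu_k$ has a positive continuous density $\nu_k'$ on $(\min\omega,\infty)$. For $z=x+iy$ with $x>0$, the Laplace transform of $K$ is
\[
\wt K(z)=\int\frac{\omega}{\omega^2+z^2}\,d\nu_k(\omega).
\]
It is positive if $y=0$, and it is not real if $y\ne0$. Now let $x\to0$. If $|y|\le\min\omega$, the real part of the integrand is nonnegative, so $\operatorname{Re}\wt K(iy)\ge0$. If $|y|>\min\omega$, then $|\operatorname{Im}\wt K(iy)|=\frac\pi2\nu_k'(|y|)>0$. Thus $1+\alpha\wt K$ has no zero in $\operatorname{Re}z\ge0$.

By the Paley--Wiener theorem \cite[Chapter~2]{GLSt}, this implies that $1+\alpha K*$ has an inverse $1+G*$ with $G\in L^1(0,\infty)$. Inversion is continuous, and $[0,\alpha_0]\times[0,\infty]$ is compact. So $G$ is continuous in $(\alpha,\lambda)$ with values in $L^1$, and $\norm G_{L^1}\ls1$. From $|\partial_1\mathbf n|^2=\jp p^{-2}-p_1^2\jp p^{-4}$ we get
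\[
\int_0^\infty K(\tau,0)\,d\tau=\int\frac{|\partial_1\mathbf n|^2}{4\pi^2E}\,dp=B_\Lambda .
\]

It remains to prove the pointwise bound. We claim that $u+\alpha K*u=F$ and $|F|\le\jp t^{-a}$ imply $|u|\ls\jp t^{-a}$, for $a=0,\frac14,\dots,\frac32$. The case $a=0$ follows from $\norm G_{L^1}\ls1$. Suppose that the claim holds for $a-\frac14$, and let $w=(1+t)^a$. Then
\[
wu+\alpha K*(wu)=wF-\alpha\int_0^tK(t-s)(w(t)-w(s))u(s)\,ds .
\]
Since $0\le w(t)-w(s)\ls\jp{t-s}^a+\jp{t-s}^{1/4}\jp s^{a-1/4}$ and $|u(s)|\ls\jp s^{1/4-a}$, the right-hand side is bounded. So $wu$ is bounded, and the claim follows by induction. Finally,
\[
G=\sum_{j=1}^{9}(-\alpha K)^{*j}+(1+G*)(-\alpha K)^{*10},
\]
where $g*g\ls g$ and $g^{*10}\ls\jp\tau^{-3/2}$. Hence $|G|\ls g$.
\end{proof}

\section{Energy Estimates}\label{sec:energy}
Throughout Sections~3 and~4, $V$ is real and $\norm V_X\le\eps\ll1$. The propagators $U$ and $W$ are then unitary. Moreover $\Gamma(t,s)\le((1+t)/(1+s))^{C\eps}$, so that
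\begin{equation}\label{eq:Gamma}
\Gamma(t,s)-1\ls\eps\,(\jp t/\jp s)^\delta,\qquad\delta=1/400 .
\end{equation}
By Lemma~\ref{lem:symbol}(i),
\begin{equation}\label{eq:Vo}
\norm{V_{\rm o}}_{\cM^0}\ls\eps\jp t^{-1/2},\quad\norm{\Dk V_{\rm o}}_\op\ls\eps\jp t^{-5/4},\quad
\norm{(U-W)(t,s)}_\op\ls\eps\jp s^{-1/4}\ \ (s\le t).
\end{equation}

\subsection{The Normal Form}
Define
\[
f(t)=\chi(D)\int_0^1V(t-h)\,dh,\qquad A=A_f,\qquad Z=R-A .
\]
The operators $A$ and $Z$ are self-adjoint, and $Z(0)=0$. We have $i\partial_tR=[H+V,R]+[V,P_-]$. By \eqref{eq:homological}, $Z$ solves $i\partial_tZ=[H+V_{\rm d},Z]+M+[V_{\rm o},R]$, where
\[
M=M_0+[V_{\rm d},A],\qquad M_0=[V-f,P_-]-iA_{\partial_tf}
\]
are off-diagonal. In integral form,
\begin{equation}\label{eq:Z}
Z(t)=-i\int_0^tW(t,s)\big(M+[V_{\rm o},A+Z]\big)(s)W(s,t)\,ds .
\end{equation}
Since $\partial_tf=\chi(D)(V(t)-V(t-1))$, the definition of $X$ gives $\norm{V-f}_\cV+\norm{\partial_tf}_\cV\ls\eps\jp t^{-5/4}$. Lemma~\ref{lem:symbol} and interpolation now yield
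\begin{gather}
\norm{M_0}_{\cM^1}\ls\eps\jp t^{-5/4},\qquad\norm{[V_{\rm d},A]}_{\cM^1}\ls\eps^2\jp t^{-3/2},\label{eq:M}\\
\norm{\jp D^{\kappa+3/4}A}_2+\norm A_{\cM^1}\ls\eps\jp t^{-1/2},\quad\norm A_3\ls\eps\jp t^{-7/8},\quad\norm A_4\ls\eps\jp t^{-17/16}.\label{eq:A}
\end{gather}

\subsection{Hilbert--Schmidt Bounds}
Let $\sigma=\norm{Q_0}_*^{1/2}$; we may assume that $\sigma>0$. Factor $Q_0=\Psi_1(0)\Psi_2(0)^*$ with $\norm{\jp D^2\jp x\Psi_j(0)}_2=\sigma$, and let $\Psi_j(t)=U(t)\Psi_j(0)$. Then
\begin{equation}\label{eq:Psi}
Q=A+Z+\Psi_1\Psi_2^*,\qquad\Psi_j(t)=W(t,0)\Psi_j(0)-i\int_0^tW(t,s)V_{\rm o}\Psi_j(s)\,ds .
\end{equation}
Set
\[
\mathcal Y=\{Z/\eps,\ \Psi_1/\sigma,\ \Psi_2/\sigma\},\qquad\wt Q=(SZ^2+\Psi_1\Psi_2^*)_{\rm d},\qquad\fm=\eps^2+\sigma^2 .
\]

\begin{proposition}\label{prop:energy}
For $Y\in\mathcal Y$ we have $\norm{Y(t)}_2\ls1$ and $\norm{\Dk Y(t)}_2\ls\Gamma(t,0)$. For $s\le t$,
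\begin{align}
\norm{Z(t)-U(t,s)Z(s)U(s,t)}_2&\ls\eps\jp s^{-1/4},\label{eq:cauchyZ}\\
\norm{\wt Q(t)-U(t,s)\wt Q(s)U(s,t)}_{\tr}&\ls\fm\jp s^{-1/4}.\label{eq:cauchyQ}
\end{align}
If $0\le h\le\min\{1,t\}$, then
\begin{equation}\label{eq:short}
\norm{Y(t)-e^{-ihH}Y(t-h)\,\mathcal U}_2\ls\jp t^{-1},
\end{equation}
where $\mathcal U=e^{ihH}$ for $Y=Z/\eps$, and $\mathcal U=1$ otherwise.
\end{proposition}

\begin{proof}
Equations \eqref{eq:Z} and \eqref{eq:Psi} are linear Volterra equations with bounded coefficients. Here and in Proposition~\ref{prop:disp}, the estimates may be performed on their Picard iterates. We can therefore assume that the norms involved are finite.

Cut the contribution of $M$ in \eqref{eq:Z} into unit intervals, and use Lemma~\ref{lem:source} and \eqref{eq:M}. Together with \eqref{eq:Vo} and \eqref{eq:A}, this gives
\[
\norm{\Dk Z(t)}_2\ls\eps\Gamma(t,0)+\eps\int_0^t\Gamma(t,s)\jp s^{-5/4}\norm{\Dk Z(s)}_2\,ds .
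\]
Without $\Dk$, the same inequality holds without $\Gamma$, since $W$ is unitary. Gronwall's lemma gives the first two bounds for $Z$. The same argument applies to $\Psi_j$.

Starting Duhamel's formula at time $s$, we get
\[
\norm{Z(t)-W(t,s)Z(s)W(s,t)}_2\ls\eps\int_s^{t+1}\jp{t'}^{-5/4}dt' .
\]
With \eqref{eq:Vo}, this implies \eqref{eq:cauchyZ}. It also implies \eqref{eq:cauchyQ}, because $W$ commutes with $P_\pm$. For \eqref{eq:short}, use in addition $\norm{V(t)}_\infty\le\eps\jp t^{-1}$.
\end{proof}

\section{Dispersive Estimates}

\subsection{Decay of the Particles}
\begin{proposition}\label{prop:disp}
For $Y\in\mathcal Y$ and $T\ge t\ge0$,
\begin{align}
\norm{\Dk W(T,t)Y(t)}_4&\ls\Gamma(T,0)\jp T^{-3/4},\label{eq:disp}\\
\norm{\Dk e^{-i(T-t)H}Y(t)}_4&\ls\Gamma(t,0)\jp T^{-3/4}.\label{eq:free}
\end{align}
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:symbol}(ii) and~\ref{lem:dyson}(i), \eqref{eq:mixed}, and \eqref{eq:A},
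\begin{equation}\label{eq:WA}
\norm{\Dk W(T,s)A(s)}_4\ls\eps\,\Gamma(T,s)\jp s^{-1/2}\jp{T-s}^{-3/4}.
\end{equation}
Let
\[
N=\sup_{0\le t\le T<\infty}\jp T^{3/4}\Gamma(T,0)^{-1}\norm{\Dk W(T,t)Z(t)}_4 .
\]
Then $\norm{R(s)}_4\ls(N+\eps)\Gamma(s,0)\jp s^{-3/4}$. Apply $\Dk W(T,t)$ to \eqref{eq:Z}. By Lemma~\ref{lem:source}, the contribution of $M$ is at most
\[
C\eps\,\Gamma(T,0)\sum_{0\le j\le T}\jp{T-j}^{-3/4}\jp j^{-5/4}\ls\eps\,\Gamma(T,0)\jp T^{-3/4}.
\]
For $V_{\rm o}R$ we use Lemma~\ref{lem:symbol}(ii) and the $L^{4/3}\to L^4$ bound. For $RV_{\rm o}$ we use the operator norm of $V_{\rm o}$ and \eqref{eq:WA}. This gives
\begin{align*}
\norm{\Dk W(T,s)V_{\rm o}R(s)}_4&\ls\eps(N+\eps)\Gamma(T,0)(T-s)^{-3/4}\jp s^{-5/4},\\
\norm{\Dk W(T,s)R(s)V_{\rm o}}_4&\ls\eps(N+\eps)\Gamma(T,0)\jp{T-s}^{-3/4}\jp s^{-5/4}.
\end{align*}
After integration in $s$ we obtain $N\ls\eps+\eps N$, and so $N\ls\eps$. For $\Psi_j$ only the first of these two terms occurs. Its initial term is controlled by Lemma~\ref{lem:dyson}(i), since
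\[
\norm{\Dk\Psi_j(0)}_{4/3}+\norm{\jp D^{\kappa+3/4}\Psi_j(0)}_2\ls\sigma .
\]
This proves \eqref{eq:disp}.

Now fix $t_*$ and restrict the supremum to $t\le t_*$. The argument uses the potential after time $t_*$ only through Lemmas~\ref{lem:dyson} and~\ref{lem:source}. It therefore applies with $W$ and $\Gamma$ built from $V\mathbf 1_{[0,t_*]}$. Taking $t=t_*$ gives \eqref{eq:free}.
\end{proof}

\subsection{Oscillatory Terms}
Let $\wt\rho=\rho[\wt Q]$.

\begin{proposition}\label{prop:err}
We have $\norm{\rho[Q(t)-R^\lin(t)]-\wt\rho(t)}_\cC\ls\fm\jp t^{-5/4}$.
\end{proposition}

\begin{proof}
By \eqref{eq:square} and \eqref{eq:Psi},
\begin{equation}\label{eq:split}
Q-R^\lin-\wt Q=(\Psi_1\Psi_2^*)_{\rm o}+(R_{\rm o}-R^\lin)+S(A^2+AZ_{\rm o}+Z_{\rm o}A).
\end{equation}
The first term satisfies the required bound by \eqref{eq:product} and \eqref{eq:disp}.

\smallskip\noindent\textbf{Step 1: the second term.}
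The off-diagonal part of \eqref{eq:Z} reads $Z_{\rm o}=Z'+Z''$, where
\begin{equation}\label{eq:Zo}
Z'=-i\int_0^tW(t,s)MW(s,t)\,ds,\qquad Z''=-i\int_0^tW(t,s)[V_{\rm o},SR^2]W(s,t)\,ds .
\end{equation}
The integrand of $Z''$ is $Y_1Y_2^*-Y_2Y_1^*$, with $Y_1=W(t,s)V_{\rm o}SR$ and $Y_2=W(t,s)R$. As in the last proof,
\begin{align*}
\norm{Y_1}_4&\ls\eps^2\jp t^\delta(t-s)^{-3/4}\jp s^{-5/4},\\
\norm{Y_2}_4&\ls\eps\jp t^\delta\big(\jp t^{-3/4}+\jp s^{-1/2}\jp{t-s}^{-3/4}\big).
\end{align*}
Hence $\int_0^t\norm{Y_1}_4\norm{Y_2}_4\,ds\ls\eps^3\jp t^{2\delta-3/2}$, and \eqref{eq:product} controls $\rho[Z'']$.

The normal form applied to the linearized equation gives
\[
R^\lin-A=-i\int_0^te^{-i(t-s)H}M_0e^{i(t-s)H}ds=:Z^\lin .
\]
So $R_{\rm o}-R^\lin=Z'-Z^\lin+Z''$. By Lemma~\ref{lem:dyson}(ii), \eqref{eq:Gamma}, \eqref{eq:M}, and \eqref{eq:conv},
\[
|\jp{B,Z'-Z^\lin}|\ls\eps^2\norm B_{\cM^{-1}}\int_0^tg(t-s)\jp t^\delta\jp s^{-5/4-\delta}ds\ls\eps^2\jp t^{-5/4}\norm B_{\cM^{-1}} .
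\]
Take $B=\varphi_{\rm o}$. By Lemma~\ref{lem:symbol}(i), its $\cM^{-1}$ norm is controlled by the norm of $\varphi$ in the dual of $\cC$. This settles the second term. The same estimates show that, for bounded off-diagonal $B$,
\begin{equation}\label{eq:local}
|\jp{B,Z_{\rm o}(t)}|\ls\eps\jp t^{-5/4}\norm B_{\cM^0}.
\end{equation}

\smallskip\noindent\textbf{Step 2: the third term.}
The $L^2$ norm of its density is $\ls\norm A_4(\norm A_4+\norm Z_4)\ls\eps^2\jp t^{-5/4}$. Since $L^{6/5}\subset\dot H^{-1}$, we also have
\[
\norm{\rho[SA^2]}_{\dot H^{-1}}\ls\norm A_2\norm A_3\ls\eps^2\jp t^{-11/8}.
\]
It remains to test the other two terms against functions $\varphi$ with $\wh\varphi$ supported in $|k|\le2$. By \eqref{eq:local} and Lemma~\ref{lem:symbol}(iv),
\[
|\Tr(\varphi S(AZ_{\rm o}+Z_{\rm o}A))|=|\jp{S\varphi_{\rm d}A+A\varphi_{\rm d}S,\,Z_{\rm o}}|\ls\eps^2\jp t^{-7/4}\norm{\nabla\varphi}_2 .\qedhere
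\]
\end{proof}

\subsection{Low Frequencies}
Propositions~\ref{prop:energy} and~\ref{prop:disp} give
\begin{equation}\label{eq:crude}
\norm{\wt\rho(t)}_1\ls\fm,\qquad\norm{\wt\rho(t)}_2\ls\fm\jp t^{2\delta-3/2}.
\end{equation}
We now remove the loss $\jp t^{2\delta}$ at the frequencies that dominate $V$. Let
\begin{gather*}
O_k(\tau)=e^{i\tau H}(e^{ik\cdot x})_{\rm d}\,e^{-i\tau H}=e^{ik\cdot x}b(D),\\
b(p)=\sum_\pm e^{\pm i\tau(E(p+k)-E(p))}P_\pm(p+k)P_\pm(p).
\end{gather*}

\begin{lemma}\label{lem:egorov}
For $0\le s\le t$ and $\tau\in\R$,
\[
\norm{U(t)^*O_k(\tau-t)U(t)-U(s)^*O_k(\tau-s)U(s)}_\op\ls|k|^\kappa\int_s^t\jp{\tau-t'}^\kappa\jp{t'}^{-5/4}dt' .
\]
\end{lemma}

\begin{proof}
We claim that $|b|\ls1$ and $|\nabla b|\ls\jp\tau|k|$. This is clear for $|k|\ge1$. For $|k|\le1$, write
\[
b-1=\sum_\pm(P_\pm(p+k)-P_\pm(p))P_\pm(p)+\sum_\pm\big(e^{\pm i\tau(E(p+k)-E(p))}-1\big)P_\pm(p+k)P_\pm(p),
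\]
and use \eqref{eq:E} and $|\nabla P_\pm|\ls\jp p^{-1}$. It follows that
\[
\norm{[V,O_k(\tau)]}_\op\le\int|\wh V(\ell)|\sup_p|b(p+\ell)-b(p)|\,d\ell\ls(\jp\tau|k|)^\kappa\norm{|\ell|^\kappa\wh V}_1 .
\]
The derivative of $U(t')^*O_k(\tau-t')U(t')$ is $iU^*[V,O_k(\tau-t')]U$. Integrating it gives the lemma.
\end{proof}

\begin{proposition}\label{prop:low}
For $t\ge1$ and $L\ge1$, we have $\norm{\wh{\wt\rho}(t)}_{L^2(|k|\le L/t)}\ls\fm\, L^{1/20}t^{-3/2}$.
\end{proposition}

\begin{proof}
Let $s=L^{10}$. If $s\ge t$, the claim follows from \eqref{eq:crude}. Suppose that $s<t$ and $|k|\le L/t$. By \eqref{eq:cauchyQ} and Lemma~\ref{lem:egorov} with $\tau=t$,
\[
\Tr(e^{ik\cdot x}\wt Q(t))=\Tr\big(e^{ik\cdot x}e^{-i(t-s)H}\wt Q(s)e^{i(t-s)H}\big)+O(\fm L^\kappa s^{-1/4}).
\]
By \eqref{eq:free} and \eqref{eq:mixed}, the $L^2_k$ norm of the first term on the right is
\[
\ls\fm\,\Gamma(s,0)^2t^{-3/2}\ls\fm L^{20\delta}t^{-3/2}.
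\]
On $|k|\le L/t$, the $L^2_k$ norm of the error is $\ls\fm L^{3/2+\kappa-5/2}t^{-3/2}\le\fm t^{-3/2}$.
\end{proof}

Use $|\wh{\wt\rho}|\ls\fm$ for $|k|\le1/t$, and sum over dyadic $L$ for the other frequencies. For $t\le1$, use \eqref{eq:crude}. Since $\kappa+1/20<1/2$, we obtain
\begin{equation}\label{eq:sharp}
\begin{aligned}
\norm{|k|^{a-2}\wh{\wt\rho}(t)}_1&\ls\fm\jp t^{-1-a}&&\text{for }a\in\{0,\kappa\},\\
\norm{|k|^{-a}\wh{\wt\rho}(t)}_2&\ls\fm\jp t^{a-3/2}&&\text{for }a\in\{1/10,1\}.
\end{aligned}
\end{equation}

\subsection{Time Increments}
\begin{proposition}\label{prop:incr}
For $t\ge2$ and $0\le h\le1$, we have $\norm{\wt\rho(t)-\wt\rho(t-h)}_{\dot H^{-1}}\ls\fm\, t^{-5/4}$.
\end{proposition}

\begin{proof}
By \eqref{eq:crude}, we may insert the cut-off $\chi(D)$. Let $s=t-h$. Interpolation between Propositions~\ref{prop:energy} and~\ref{prop:disp} gives, for $Y\in\mathcal Y$, $0\le u\le1$, and $2\le r\le4$,
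\begin{equation}\label{eq:Lr}
\norm{\Dk Y(t)}_r+\norm{\Dk e^{-iuH}Y(s)}_r\ls t^{\delta-3/2+3/r}.
\end{equation}
We first replace $\wt Q(t)$ by $e^{-ihH}\wt Q(s)e^{ihH}$. By \eqref{eq:short} and the case $r=3$ of \eqref{eq:Lr}, this changes the density by $O(\fm t^{\delta-3/2})$ in $L^{6/5}\subset\dot H^{-1}$. It is then enough to bound the variation, for $u\in[0,1]$, of
\[
\chi(D)\rho[Y_1(u)Y_2(u)^*],\qquad Y_j(u)=e^{\mp iuE(D)}P_\pm Y^{(j)}(s),\quad Y^{(j)}\in\mathcal Y,
\]
with the same sign for $j=1,2$. Let $N=16t$ and split $Y_2=(1-\chi(D/N))Y_2+\chi(D/N)Y_2$.

In the first part, the cut-off $\chi(D)$ allows us to replace $Y_1$ by $(1-\chi(4D/N))Y_1$. By \eqref{eq:Lr} with $r=12/5$, the $L^{6/5}$ norm of this part is
\[
\ls N^{-2\kappa}t^{2\delta-1/2}\ls t^{2\delta-13/10}.
\]

We differentiate the second part in $u$. This produces the factor $\mp ik\cdot\int_0^1\nabla E(p+u'k)\,du'$, where $p+k$ and $p$ are the frequencies of $Y_1$ and $Y_2$. The $\dot H^{-1}$ norm of the derivative is thus controlled by the $L^2$ norm of a bilinear multiplier applied to $\Dk Y_1$ and $\Dk Y_2$. Its symbol is
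\[
\chi(k)\chi(p/N)\jp{p+k}^{-\kappa}\jp p^{-\kappa}\int_0^1\nabla E(p+u'k)\,du' .
\]
The dyadic piece $\jp p\sim2^j$ has size $2^{j/5}$. It is smooth at scale $2^j$ in $p$ and at scale $1$ in $k$, so its Fourier transform has $L^1$ norm $\ls2^{j/5}$. The multiplier is therefore a superposition of products of translates, with total weight $\ls N^{1/5}$. By \eqref{eq:Lr} with $r=4$, this part is $\ls N^{1/5}t^{2\delta-3/2}\ls t^{2\delta-13/10}$. Since $2\delta-13/10<-5/4$, the proof is complete.
\end{proof}

The bounds \eqref{eq:crude} and \eqref{eq:sharp} and Proposition~\ref{prop:incr} show that $\norm{|x|^{-1}*\wt\rho}_X\ls\fm$. Together with Proposition~\ref{prop:err}, \eqref{eq:Xemb}, and Lemma~\ref{lem:response}, this proves \eqref{eq:goal}.

\section{Proof of the Main Results}

\subsection{Existence and Uniqueness}
\begin{lemma}\label{lem:lip}
Let $T<\infty$, and let $V,V'$ lie in a bounded subset of $L^{100}(0,T;\cV)$. For $t\le T$, the operator $Q(t)$ is Hilbert--Schmidt, $\rho[Q(t)]\in\cC$, and
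\[
\norm{\cT(V)(t)-\cT(V')(t)}_\cV\le C\norm{V-V'}_{L^{100}(0,t;\cV)} .
\]
The constant depends on $T$, on $Q_0$, and on the bounded set.
\end{lemma}

\begin{proof}
We first bound $\rho[Q(t)]$ for complex $V$ in a bounded set. All the constants in this proof may depend on the data listed above. The quantity $\Gamma$ is bounded, and so are the propagators and their inverses. The identity \eqref{eq:square} remains true. So do \eqref{eq:Z} and \eqref{eq:Zo}, with $A=0$, $Z=R$, and $M=[V,P_-]$.

Lemma~\ref{lem:source} and Gronwall's lemma bound $\norm R_2$. As in Proposition~\ref{prop:disp}, the function $N(t)=\sup_{t\le t'\le T}\norm{\Dk W(t',t)R(t)}_4$ satisfies
\[
N(t)\ls1+\int_0^t(t-s)^{-3/4}\norm{V(s)}_\cV N(s)\,ds\ls1+\norm N_{L^{10}(0,t)} .
\]
So $N$ is bounded, and the same holds for $\norm{\Psi_j}_2+\norm{\Psi_j}_4$. Indicating the potential by a subscript, we have
\[
R_V^*=R_{\overline V},\qquad U_V(t)^{-1}=U_{\overline V}(t)^*,\qquad W_V(s,t)=W_{\overline V}(t,s)^* .
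\]
By \eqref{eq:mixed}, the densities of $R_{\rm d}=SR^2$ and $UQ_0U^{-1}$ are then bounded in $L^1\cap L^2\subset\cC$. For $R_{\rm o}=Z'+Z''$, we bound $\rho[Z']$ by Lemma~\ref{lem:dyson}(ii), since $g\in L^{100/99}(0,T)$. We bound $\rho[Z'']$ by \eqref{eq:product}. Thus $\rho[Q(t)]$ is bounded in $\cC$. For a fixed $\varphi$, the regularized traces in \eqref{eq:density} are also bounded uniformly in $n$.

Let $\eta=\norm{V'-V}_{L^{100}(0,t;\cV)}>0$, and let $Q_z$ correspond to $V+z(V'-V)$ on $[0,t]$. The Dyson series shows that $z\mapsto Q_z(t)$ is entire in the operator norm. It is locally bounded in the Hilbert--Schmidt norm, so the regularized traces are entire. By Vitali's theorem, $\jp{\varphi,Q_z(t)}$ is entire too. The potentials with $|z|\le2+1/\eta$ form a bounded set, so Cauchy's estimate gives $\norm{\rho[Q_1(t)]-\rho[Q_0(t)]}_\cC\ls\eta$, where the subscripts denote $z=1$ and $z=0$. Finally, $\cK$ maps $L^{100}(0,t;\cV)$ to $L^\infty(0,t;\cV)$, and $(1+\alpha\cK)^{-1}$ is bounded on the latter space.
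\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $\eps=2C_1\eps_0$. If $\bar\eps$ is small, \eqref{eq:goal} shows that $\cT$ preserves the set of real potentials with $\norm V_X\le\eps$. Let $V_0=0$ and $V_{j+1}=\cT(V_j)$. By Lemma~\ref{lem:lip}, the functions $w_j(t)=\norm{V_{j+1}(t)-V_j(t)}_\cV^{100}$ satisfy $w_{j+1}(t)\le C_T\int_0^tw_j$ on each interval $[0,T]$. Hence $V_j$ converges in $\cV$, locally uniformly in time. The limit $V$ satisfies $V=\cT(V)$ and $\norm V_X\le\eps$, which gives \eqref{eq:decay}. Uniqueness follows from Lemma~\ref{lem:lip} and Gronwall's lemma.
\end{proof}

\subsection{Modified Scattering and Charge Renormalization}
\begin{proof}[Proof of Theorem~\ref{thm:2}]
\textbf{Step 1: the wave operator.}
Let $t\ge1$ and $\jp xu\in L^2$. Taylor's formula gives
\[
\norm{O_k(-t)-e^{ik\cdot x}e^{-itk\cdot\bv}}_\op\ls\min\{1,|k|+t|k|^2\}\ls|k|^\kappa t^{1/5}.
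\]
Lemma~\ref{lem:egorov} with $\tau=s=0$ gives $\norm{U(t)^*O_k(-t)U(t)-O_k(0)}_\op\ls|k|^\kappa t^{3/20}$. Also, $\norm{(O_k(0)-1)u}_2\ls|k|^\kappa\norm{\jp xu}_2$. Therefore
\begin{equation}\label{eq:velocity}
\norm{(e^{-itk\cdot\bv}-e^{-ik\cdot x})U(t)u}_2\ls|k|^\kappa t^{1/5}\norm{\jp xu}_2 .
\end{equation}
Let $\Omega(t)=e^{i\theta(t,\bv)}e^{itH}U(t)$. Integrating \eqref{eq:velocity} against $\wh V(t,-k)$, we get
\[
\norm{\partial_t\Omega(t)u}_2=\norm{(V(t,t\bv)-V(t,x))U(t)u}_2\ls t^{-21/20}\norm{\jp xu}_2 .
\]
So the unitary operators $\Omega(t)$ converge strongly. By \eqref{eq:cauchyZ} and \eqref{eq:A}, $U^*QU$ converges in the Hilbert--Schmidt norm. Hence $\Omega U^*QU\Omega^*$ converges in that norm to some $Q_\infty$.

By \eqref{eq:cauchyQ}, $U^*\wt QU$ converges in the trace norm. Moreover $\norm{Q_{\rm d}-\wt Q}_{\tr}\ls\eps\norm A_2\to0$. Since $\Omega U^*$ commutes with $P_\pm$, the diagonal parts converge in the trace norm.

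\smallskip\noindent\textbf{Step 2: the total charge.}
We use the argument behind the index of a pair of projections \cite{ASS}. Let $R_\pm=\pm P_\pm RP_\pm$ and $Y=P_+RP_-$. By \eqref{eq:square},
\[
R_\pm\ge0,\qquad R_+-R_+^2=YY^*,\qquad R_--R_-^2=Y^*Y .
\]
Since $\norm R_\op\ls\eps$ is less than $1/2$, the operators $R_+$ and $R_-$ have the same nonzero eigenvalues, with multiplicity. Thus $\Tr R_{\rm d}=0$, and $\mu(\R^3)=\lim\Tr Q_{\rm d}(t)=\Tr Q_0$.

\smallskip\noindent\textbf{Step 3: the potential.}
By \eqref{eq:velocity}, $(e^{-i\xi\cdot x/t}-e^{-i\xi\cdot\bv})U(t)\to0$ strongly, uniformly for bounded $\xi$. Step~1 then gives, locally uniformly in $\xi$,
\[
\wh{\wt\rho}(t,\xi/t)=(2\pi)^{-3}\Tr(e^{-i\xi\cdot x/t}\wt Q(t))\longrightarrow(2\pi)^{-3}\int e^{-i\xi\cdot v}d\mu(v)=\wh\mu(\xi).
\]
Let $\rho^\sharp=(1+\alpha\cK)^{-1}\wt\rho$ and $F_t(\xi)=\wh{\rho^\sharp}(t,\xi/t)$. Then
\[
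F_t(\xi)=\wh{\wt\rho}(t,\xi/t)+\int_0^tG(\tau,\xi/t)\,\wh{\wt\rho}(t-\tau,\xi/t)\,d\tau .
\]
By Lemma~\ref{lem:response} and \eqref{eq:crude}, $|F_t|\ls\fm$, and $F_t\to(1+\alpha B_\Lambda)^{-1}\wh\mu$ pointwise. By \eqref{eq:sharp} with $a=1/10$ and \eqref{eq:conv}, we also have $\norm{|\xi|^{-1/10}F_t}_2\ls\fm$ for $t\ge1$. This controls large $\xi$ uniformly in $t$. Hence $|\xi|^{-2}F_t$ converges in $L^1$, and $|\xi|^{-1}F_t$ converges in $L^2$.

Proposition~\ref{prop:err} and Lemma~\ref{lem:response} give
\[
V=\alpha|x|^{-1}*\rho^\sharp+V^\flat,\qquad\norm{V^\flat(t)}_\cV\ls\jp t^{-5/4}.
\]
Under the rescaling $V\mapsto tV(t,t\,\cdot)$, the term $V^\flat$ tends to zero in $L^\infty\cap\dot H^1$. The first term becomes the function with Fourier transform $4\pi\alpha|\xi|^{-2}F_t(\xi)$. This proves \eqref{eq:selfsim}. The last assertion follows from
\[
\theta(t,v)=\theta(1,v)+\int_1^tsV(s,sv)\,\frac{ds}s .\qedhere
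\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{ASS} J.~Avron, R.~Seiler, and B.~Simon, \emph{The index of a pair of projections}, J. Funct. Anal. 120 (1994), 220--237.
\bibitem{BHS} A.~Borie, S.~Hadama, and J.~Sabin, \emph{Scattering for the positive density Hartree equation}, arXiv:2504.19552.
\bibitem{CS} \'E.~Canc\`es and G.~Stoltz, \emph{A mathematical formulation of the random phase approximation for crystals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012), 887--925.
\bibitem{CI} P.~Chaix and D.~Iracane, \emph{From quantum electrodynamics to mean-field theory. I}, J. Phys. B 22 (1989), 3791--3814.
\bibitem{CHP} T.~Chen, Y.~Hong, and N.~Pavlovi\'c, \emph{On the scattering problem for infinitely many fermions in dimensions $d\ge3$ at positive temperature}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 393--416.
\bibitem{CuiShi} H.~Cui and L.~Shi, \emph{Global existence and scattering of a class of two-dimensional Euler--Poisson--Korteweg systems}, arXiv preprint, October 2026.
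\bibitem{DSM} E.~Danesi, A.-S.~de Suzzoni, and U.~Morellini, \emph{Strichartz estimates and scattering for the massless reduced Dirac--Fock equation}, arXiv:2610.27818.
\bibitem{Do} J.~D. Dollard, \emph{Asymptotic convergence and the Coulomb interaction}, J. Math. Phys. 5 (1964), 729--738.
\bibitem{GLS} P.~Gravejat, M.~Lewin, and \'E.~S\'er\'e, \emph{Ground state and charge renormalization in a nonlinear model of relativistic atoms}, Comm. Math. Phys. 286 (2009), 179--215.
\bibitem{GLSt} G.~Gripenberg, S.-O.~Londen, and O.~Staffans, \emph{Volterra Integral and Functional Equations}, Cambridge University Press, 1990.
\bibitem{HLSe} C.~Hainzl, M.~Lewin, and \'E.~S\'er\'e, \emph{Existence of a stable polarized vacuum in the Bogoliubov--Dirac--Fock approximation}, Comm. Math. Phys. 257 (2005), 515--562.
\bibitem{HLSp} C.~Hainzl, M.~Lewin, and C.~Sparber, \emph{Existence of global-in-time solutions to a generalized Dirac--Fock type evolution equation}, Lett. Math. Phys. 72 (2005), 99--113.
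\bibitem{HN} N.~Hayashi and P.~I. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. 120 (1998), 369--389.
\bibitem{KLYY} M.~Kawamoto, J.~Lee, C.~Yang, and C.~You, \emph{Modified scattering for infinite-rank Hartree--Fock equations}, arXiv:2610.38676.
\bibitem{LS} M.~Lewin and J.~Sabin, \emph{The Hartree equation for infinitely many particles. II. Dispersion and scattering in 2D}, Anal. PDE 7 (2014), 1339--1363.
\bibitem{NY1} T.~T. Nguyen and C.~You, \emph{Plasmons for the Hartree equations with Coulomb interaction}, arXiv:2306.03800.
\bibitem{NY2} T.~T. Nguyen and C.~You, \emph{Modified scattering for long-range Hartree equations of infinite rank near vacuum}, arXiv:2408.15860.
\bibitem{NY3} T.~T. Nguyen and C.~You, \emph{Asymptotic stability of Hartree--Fock homogenous equilibria in $\R^d$}, arXiv:2604.18952.
\bibitem{Sh} J.~Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.
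\end{thebibliography}

\end{document}
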